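# The tree property at the successor of every singular cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a proper class of supercompact cardinals we obtain a model of ZFC + GCH in which the successor of every singular cardinal λ has the tree property, and even the super tree property ITP. This answers a question of Golshani and Hayut. In the model, ITP at λ⁺ is indestructible under forcing of size less than λ and under λ⁺-closed forcing.

## 1. Introduction

Magidor and Shelah [MS] proved that λ⁺ has the tree property whenever λ is a singular limit of strongly compact cardinals. From a hypothesis slightly stronger than a huge cardinal, they also forced the tree property at $\aleph_{\omega+1}$. The best later results known to me are the following.

* **At $\aleph_{\omega+1}$.** Sinapova [Si] and Neeman [N] reduced the hypothesis to ω supercompact cardinals. Fontanella [F] obtained the strong tree property, and Hachtman and Sinapova [HS] obtained ITP.
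* **At many successors of singulars.** For each countable ordinal ϑ, Golshani and Hayut [GH] obtained the tree property at the first ϑ successors of singular cardinals. They asked whether it can hold at the successor of every singular cardinal. Adkisson [A3] strengthened their theorem to ITP. He also obtained the strong tree property at certain sets of successors of singulars of many cofinalities, omitting $\aleph_{\omega+1}$ [A2, A3]. In a different direction, [CHMNSU] obtains the tree property on an interval of regular cardinals reaching from $\aleph_2$ past $\aleph_{\omega^2+1}$.
* **At all successors of singulars.** Weaker conclusions were known. Lambie-Hanson [L2] obtained the narrow system property everywhere. Jakob and Poveda [JP] obtained the failure of approachability at every singular cardinal, which excludes *special* Aronszajn trees at their successors.
* **Indestructibility.** Hayut and Magidor [HM] made the tree property indestructible under all small forcing at $\aleph_{\omega^2+1}$, and under small σ-closed forcing at $\aleph_{\omega+1}$. They left open indestructibility at $\aleph_{\omega+1}$ under $\aleph_{\omega+1}$-closed forcing. Lambie-Hanson [L1] asked whether $\aleph_{\omega+1}$ can have the strong system property.

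Our main theorem answers these three questions. Definitions are in Section 2.

**Theorem A.** *If ZFC with a proper class of supercompact cardinals is consistent, then so is ZFC + GCH together with the following. For every singular cardinal λ:*

1. *ITP(λ⁺) holds. In particular, there are no λ⁺-Aronszajn trees.*
2. *ITP(λ⁺) holds after forcing with $\mathbb R\times\mathbb S$, whenever $\mathbb R$ is a λ⁺-closed set forcing and $|\mathbb S|<\lambda$.*
3. *λ⁺ has the strong system property.*

By Specker's theorem, GCH gives an Aronszajn tree at the successor of every regular cardinal. So in this model the tree property holds at every successor cardinal at which GCH permits it.

Theorem A rests on a theorem of ZFC. Let $(\ast)_\lambda$ be the statement:

> λ is a singular strong limit cardinal, and for every infinite cardinal χ < λ, some κ with χ < κ < λ is generically supercompact by χ⁺-closed forcing.

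**Theorem B.** *Assume $(\ast)_\lambda$. Then ITP(λ⁺) holds in V and in every extension by a poset of size less than λ. Moreover, λ⁺ has the strong system property.*

The result is new even at the first singular cardinal. It applies to Magidor's model for stationary reflection [M].

**Theorem C.** *If there are infinitely many supercompact cardinals, there is a forcing extension in which (1)–(3) hold for $\lambda=\aleph_\omega$, the approachability property holds at $\aleph_\omega$, and every stationary subset of $\aleph_{\omega+1}$ reflects.*

Fontanella and Magidor [FM] had combined the tree property with stationary reflection at $\aleph_{\omega^2+1}$.

**Method.** We follow the two-step plan of [MS]: one embedding narrows the tree, and a second finds branches. The earlier constructions at $\aleph_{\omega+1}$ carry out the first step by turning the successor of a carefully chosen singular cardinal into $\omega_1$. That choice depends on λ, which obstructs a global result. The new ingredient, in Section 3, shows that closure of the forcing that adds the embedding is enough, so no such choice is needed. The idea of catching an ineffable branch in a small family of branches comes from [HS]. The forcing is the usual iteration of Levy collapses, as in [M] and [L2].

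## 2. Preliminaries

We write $q\le p$ when q is stronger than p. A poset is *ν-closed* if descending sequences of length less than ν have lower bounds. We use the following standard facts, where ν is regular; see [C].

* **Easton's lemma.** If $\mathbb Q$ is ν-closed and $|\mathbb S|<\nu$, then forcing with $\mathbb Q$ over $V^{\mathbb S}$ adds no sequences of length less than ν of elements of $V^{\mathbb S}$.
* **Absorption.** If $\mathbb R$ is ν-closed and $|\mathbb R|+\nu\le\gamma=\gamma^{<\nu}$, then $\mathbb R\times\mathrm{Col}(\nu,\gamma)$ is forcing equivalent to $\mathrm{Col}(\nu,\gamma)$.
* **Lévy–Solovay.** Forcing of size less than κ preserves the supercompactness of κ.

### Lists

Let μ be regular and uncountable, let Θ ≥ μ, and let $D=P_\mu\Theta$, ordered by inclusion. The club filter on D is μ-complete, and clubs are closed under directed unions of size less than μ.

A *list* is a sequence $d=\langle d_x:x\in D\rangle$ with $d_x\subseteq x$. It is *thin* if $|\{d_y\cap x:y\supseteq x\}|<\mu$ for cofinally many x. This covers the usual variants of the definition. An *ineffable branch* is a set $b\subseteq\Theta$ such that $\{x:d_x=b\cap x\}$ is stationary.

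ITP(μ) says that, for every Θ ≥ μ, every thin list has an ineffable branch. It implies the strong tree property and the tree property at μ; see [W].

For a thin list put
$$L_x=\{t\subseteq x: d_y\cap x=t\text{ for cofinally many }y\}.$$
Thinness and the μ-directedness of D give:

* $0<|L_x|<\mu$;
* if $x\subseteq y$ and $t\in L_y$, then $t\cap x\in L_x$;
* for each x, we have $d_y\cap x\in L_x$ for all sufficiently large y.

A *branch* is a set $b\subseteq\Theta$ with $b\cap x\in L_x$ for all x. Every ineffable branch is a branch. For a set B of branches write $B{\restriction}x=\{b\cap x:b\in B\}$.

### Systems

Let μ = λ⁺. A *strong system* [MS] consists of nonempty levels $T_\alpha\subseteq\{\alpha\}\times\lambda$ for α < μ, and relations $R_c$ for c < χ, going from lower to higher levels, such that:

* (tree-likeness) if $a\,R_c\,e$ and $b\,R_c\,e$, and a lies on a lower level than b, then $a\,R_c\,b$;
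* if α < β and $b\in T_\beta$, then $a\,R_c\,b$ for some $a\in T_\alpha$ and some c.

Allowing the levels to be indexed by an unbounded subset of μ makes no difference. A *cofinal branch* is a set that meets unboundedly many levels and is linearly ordered by a single $R_c$. The *strong system property* says that every strong system with fewer than λ relations has a cofinal branch.

### Generic embeddings

A cardinal κ is *generically supercompact by ν-closed forcing* if for every cardinal γ ≥ κ some ν-closed poset adds an elementary embedding $j:V\to M$, with M transitive, such that
$$\operatorname{crit}(j)=\kappa,\qquad j(\kappa)>\gamma,\qquad j[\gamma]\in M.$$
We call this a *γ-embedding*. Only its restriction to a large rank initial segment is ever used, so we may speak of a name for j.

If $|X|\le\gamma$, then $j[X]$ belongs to M and has size less than j(κ) there. To see this, apply j to an enumeration of X.

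Suppose $\mathbb S$ is a poset whose underlying set is contained in some χ < κ, and G is $\mathbb S$-generic. Then $j(\mathbb S)=\mathbb S$. So forcing over V[G] with the poset that adds j gives a lifted γ-embedding $V[G]\to M[G]$.

## 3. Stable colours

**Lemma 3.1.** *Let F be a proper μ-complete filter on a set D. Let ν ≥ ω and τ ≥ 2 be cardinals, and let $\mathbb Q$ be ν⁺-closed. Suppose sets $Y(r,c)\subseteq D$ are given for $r\in\mathbb Q$ and c < ν, with $Y(r',c)\subseteq Y(r,c)$ whenever $r'\le r$. Assume one of the following:*

*(a) $\tau^{<\nu}<\mu$, and $\bigcup_{c<\nu}Y(r,c)=D$ for every r;*

*(b) $\tau^{\nu}<\mu$, and $\bigcup_{c<\nu}Y(r,c)\in F$ for every r.*

*Then there are $q\in\mathbb Q$ and c < ν such that $\bigcap_{r\in K}Y(r,c)$ is F-positive for every set K of at most τ conditions below q.*

*Proof.* Suppose not. We choose conditions $q_s$, for sequences s of length at most ν with values in τ, so that $q_t\le q_s$ whenever t extends s.

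Start with any condition, and take lower bounds at limit lengths, including length ν. If s has length c < ν, the conclusion fails for $(q_s,c)$. So we can choose $q_{s^\frown\xi}\le q_s$ for ξ < τ, with repetitions allowed, such that
$$E_s:=D\setminus\bigcap_{\xi<\tau}Y(q_{s^\frown\xi},c)\in F.$$
There are at most $\tau^{<\nu}<\mu$ such sets $E_s$.

For h of length ν put $E_h=\bigcup_{c<\nu}Y(q_h,c)$. In case (a) these sets all equal D. In case (b) they are fewer than μ members of F. In either case some x belongs to all the sets $E_s$ and $E_h$.

Define $h:\nu\to\tau$ recursively. Since $x\in E_{h\restriction c}$, we can choose h(c) so that $x\notin Y(q_{h\restriction(c+1)},c)$. By monotonicity, $x\notin Y(q_h,c)$ for every c. This contradicts $x\in E_h$. ∎

From here to the end of Section 5, λ is a singular strong limit cardinal, θ = cf λ, μ = λ⁺, and χ is a cardinal with θ ≤ χ < λ. Note that $\lambda^{<\theta}=\lambda$. Thus case (a) applies with τ = λ and ν = θ, even though $\lambda^\theta\ge\mu$.

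Let D be a μ-directed partial order, and let $\dot g$ be a $\mathbb Q$-name for a function from D into a ground model set of colours. Put
$$Y_{\dot g}(r,c)=\{x\in D:\text{some }r'\le r\text{ forces }\dot g(x)=c\}.$$
Call (q,c) **τ-stable** for $\dot g$ if $\bigcap_{r\in K}Y_{\dot g}(r,c)$ is cofinal in D for every set K of at most τ conditions below q.

**Proposition 3.2.** *Let $\mathbb Q$ be χ⁺-closed, let $\dot g$ name a function $D\to\theta\times\chi$, and let $\tau_i<\lambda$ be infinite cardinals for i < θ. Then there are q and (i,c) such that (q,(i,c)) is $\tau_i$-stable for $\dot g$.*

*Proof.* The cones $\{y:y\ge x\}$ generate a μ-complete filter whose positive sets are the cofinal sets. Put $Z(r,i)=\bigcup_{c<\chi}Y_{\dot g}(r,(i,c))$. Apply Lemma 3.1(a) to these sets, with ν = θ and τ = λ. We get $q_0$ and i such that the cones and the sets $Z(r,i)$, for $r\le q_0$, generate a proper μ-complete filter F.

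Now $\tau_i^{\chi}<\lambda$. Apply Lemma 3.1(b) below $q_0$ to F and the sets $Y_{\dot g}(r,(i,c))$, with ν = χ and $\tau=\tau_i$. This gives the conclusion, since F-positive sets are cofinal. ∎

Next we pass to a small extension. Let $\mathbb S$ be a poset whose underlying set is contained in χ, let G be $\mathbb S$-generic, and put $V'=V[G]$. The poset $\mathbb S$ may be trivial, and that case suffices for Theorem A(1).

Cardinals above χ are preserved in V′. For τ ≥ χ, every subset of V of size at most τ in V′ is covered by a set of size at most τ in V.

**Corollary 3.3.** *In V, let $\mathbb Q$ and $\langle\tau_i:i<\theta\rangle$ be as in Proposition 3.2. In V′, let $\dot f$ be a $\mathbb Q$-name for a function $P_\mu\Theta\to\theta$. Then in V′ some pair (q,i) is $\tau_i$-stable for $\dot f$.*

*Proof.* We may assume $\tau_i\ge\chi$ for all i. Regard $\dot f$ as an $\mathbb S\times\mathbb Q$-name, and suppose $s_0\in\mathbb S$ forces that it is a counterexample. The set $D_0=(P_\mu\Theta)^V$ is cofinal in the $P_\mu\Theta$ of any $\mathbb S$-extension.

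In V, let $\dot g$ be a $\mathbb Q$-name for a function assigning to each $x\in D_0$ a pair (i,s) such that $s\le s_0$ and $(s,r)\Vdash\dot f(x)=i$ for some r in the $\mathbb Q$-generic filter. Such pairs exist by density. Let (q,(i,s)) be $\tau_i$-stable for $\dot g$. Then $s\le s_0$, and s forces
$$Y_{\dot g}(r,(i,s))\subseteq Y_{\dot f}(r,i)\quad\text{for all }r.$$
By covering, s forces that (q,i) is $\tau_i$-stable for $\dot f$. This contradicts the choice of $s_0$. ∎

## 4. The super tree property

Keep $\mathbb S$ and V′ as above. Fix in V an increasing sequence $\langle\lambda_i:i<\theta\rangle$ of cardinals above χ with supremum λ. In V′, let d be a thin list on $D=P_\mu\Theta$, and write
$$L_x=\bigcup_{i<\theta}L_{x,i},\qquad 0<|L_{x,i}|\le\lambda_i.$$

The following preservation lemma is due to Magidor and Shelah [MS] for trees, and to Adkisson [A1] for lists. Stability gives a short proof.

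**Lemma 4.1.** *If $\mathbb Q$ is χ⁺-closed in V, then forcing with $\mathbb Q$ over V′ adds no new branch of d.*

*Proof.* Work in V′. Suppose, after restricting $\mathbb Q$ below a condition, that $\dot b$ is forced to be a new branch. Let $\dot f(x)$ name the least i with $\dot b\cap x\in L_{x,i}$. By Corollary 3.3, take a $\lambda_i^+$-stable pair (q,i). Put
$$P_x=\{t:\text{some }r\le q\text{ forces }\dot b\cap x=t\}.$$

We claim that $|P_x|\le\lambda_i$. Otherwise choose $\lambda_i^+$ conditions $r\le q$ forcing distinct values of $\dot b\cap x$, and choose $y\supseteq x$ in all the corresponding sets $Y_{\dot f}(r,i)$. Each of these values is then the restriction of a member of $L_{y,i}$, which is impossible.

For $x\subseteq y$, restriction maps $P_y$ onto $P_x$. Each $t\in P_x$ has two distinct extensions in some $P_y$, since otherwise a condition below q forcing $\dot b\cap x=t$ would decide $\dot b$. As $|P_x|<\mu$, a single y works for all $t\in P_x$.

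Choose an increasing sequence $\langle x_\xi:\xi<\lambda_i^+\rangle$ such that $x_{\xi+1}$ works in this way for $x_\xi$. Let $x^*\in D$ be its union, and fix $t\in P_{x^*}$. For each ξ some $t_\xi\in P_{x^*}$ agrees with t on $x_\xi$ but not on $x_{\xi+1}$. The $t_\xi$ are distinct, contradicting the claim. ∎

### Proof of the first assertion of Theorem B

Assume $(\ast)_\lambda$ in V. For each i < θ choose $\kappa_i\in(\lambda_i,\lambda)$ that is generically supercompact by $\lambda_i^+$-closed forcing in V. Work in V′, and fix $\gamma\ge 2^{|D|}$. We find an ineffable branch of d.

**Step 1: narrowing.** Take a poset $\mathbb Q$, χ⁺-closed in V, that adds a γ-embedding $j:V'\to M$ with critical point $\kappa_0$. In the extension put
$$z=\bigcup j[D],\qquad u=j(d)_z.$$
Here $z\in j(D)$, because $j[D]$ belongs to M and has size less than j(μ) there. If $C\in V'$ is club in D, then z is the union of the small directed set $j[C]\subseteq j(C)$. Therefore
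$$z\in j(C)\quad\text{for every club }C\in V'. \tag{1}$$

Since z contains j(y) for every $y\in D$, we have $u\cap j(x)\in j(L_x)$ for every $x\in D$. Since $\theta<\kappa_0$, we have $j(L_x)=\bigcup_{i<\theta}j(L_{x,i})$. Let $\dot f(x)$ name the least i such that
$$u\cap j(x)\in j(L_{x,i}).$$

By Corollary 3.3, fix a pair (q,i) that is $\kappa_i$-stable for $\dot f$. Write $Y_r=Y_{\dot f}(r,i)$. Let $\mathcal F\in V'$ consist of the cones of D and the sets $Y_r$ for $r\le q$. Any $\kappa_i$ members of $\mathcal F$ have a common element, and $|\mathcal F|\le\gamma$.

**Step 2: a small family of branches.**

*Claim.* In V′ there are a set B of at most $\lambda_i$ branches and an $x_0\in D$ with the following property. For all $x\supseteq x_0$ and $r\le q$, there is $y\in Y_r$ with $y\supseteq x$ such that
$$\forall t\in L_{y,i}\ \big(t\cap x\in L_{x,i}\ \Longrightarrow\ t\cap x\in B{\restriction}x\big). \tag{2}$$

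*Proof.* Force over V′ with a poset, $\lambda_i^+$-closed in V, that adds a γ-embedding $k:V'\to N$ with critical point $\kappa_i$. The family $k[\mathcal F]\subseteq k(\mathcal F)$ belongs to N and has size less than $k(\kappa_i)$ there. By elementarity there is
$$y^*\in\bigcap k[\mathcal F].$$
Since k fixes i and $\lambda_i$, we can enumerate $k(L)_{y^*,i}$ as $\langle v_\eta:\eta<\lambda_i\rangle$. Put
$$b_\eta=\{\alpha<\Theta:k(\alpha)\in v_\eta\}.$$

Let B consist of those $b_\eta$ that are branches of d. Each of them lies in V′ by Lemma 4.1. By Easton's lemma, B lies in V′ and has size at most $\lambda_i$ there.

For each $b_\eta$ that is not a branch, choose $w_\eta\in D$ with $b_\eta\cap w_\eta\notin L_{w_\eta}$. By Easton's lemma again, some $x_0\in D$ contains all the $w_\eta$. Thus, if $x\supseteq x_0$ and $b_\eta\cap x\in L_x$, then $b_\eta\in B$.

Now fix $x\supseteq x_0$ and $r\le q$. We have $y^*\in k(Y_r)$ and $y^*\supseteq k(x)$. Suppose that $v_\eta\cap k(x)\in k(L_{x,i})$. Since $|L_{x,i}|<\kappa_i$, we have $k(L_{x,i})=k[L_{x,i}]$. So $v_\eta\cap k(x)=k(s)$ for some $s\in L_{x,i}$. Then $b_\eta\cap x=s$, whence $b_\eta\in B$ and $v_\eta\cap k(x)\in k(B{\restriction}x)$.

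Thus $y^*$ witnesses in N the image under k of the required assertion about x and $Y_r$. The claim follows by elementarity. ∎

**Step 3: one member of B is ineffable.** We return to $\mathbb Q$ and j. First we show that
$$q\Vdash u\cap j(x)\in j(B{\restriction}x)\qquad\text{for every }x\in D. \tag{3}$$

Fix x and $r\le q$. Since $Y_r$ is cofinal, there are $x'\supseteq x\cup x_0$ and $r'\le r$ forcing $\dot f(x')=i$. Apply the claim to x′ and r′ to get $y\in Y_{r'}$. Choose $r''\le r'$ forcing $\dot f(y)=i$. Then r″ forces both
$$u\cap j(y)\in j(L_{y,i})\quad\text{and}\quad u\cap j(x')\in j(L_{x',i}).$$
Applying j to (2), we see that r″ forces $u\cap j(x')\in j(B{\restriction}x')$, and hence $u\cap j(x)\in j(B{\restriction}x)$. By density, (3) holds.

Choose $x_1\in D$ on which distinct members of B differ, and force below q. By (3) there is a unique $b^*\in j(B)$ that agrees with u on $j(x_1)$. For $x\supseteq x_1$, the member of j(B) supplied by (3) must again be $b^*$. Hence $u=b^*\cap z$. This says that $z\in j(S)$, where
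$$S=\bigcup_{b\in B}\{x\in D:d_x=b\cap x\}.$$

By (1) and elementarity, S is stationary in V′. Since $|B|<\mu$, one of the sets in this union is stationary. So d has an ineffable branch. ∎

## 5. Strong systems

We prove the second assertion of Theorem B. Work in V. Let a strong system with relations $R_c$, c < χ, be given. By adding empty relations we may assume θ ≤ χ < λ. Choose $\lambda_i$ and $\kappa_i$ as in Section 4.

Let a χ⁺-closed poset add a μ-embedding j with critical point $\kappa_0$. Let u be a node of the image system on level $\sup j[\mu]<j(\mu)$. For α < μ, let $\dot g(\alpha)$ name a pair $(i,c)\in\theta\times\chi$ such that
$$(j(\alpha),\xi)\ j(R_c)\ u\quad\text{for some }\xi<j(\lambda_i).$$
Such a pair exists because the system is strong and $\theta,\chi<\kappa_0$. By Proposition 3.2, fix a $\kappa_i$-stable pair (q,(i,c)), and write $Y_r=Y_{\dot g}(r,(i,c))$.

Call α < β *linked* if $(\alpha,\xi)\,R_c\,(\beta,\eta)$ for some $\xi,\eta<\lambda_i$. If $r\le q$ forces $\dot g(\alpha)=(i,c)$, then α is linked to every β > α in $Y_r$. Indeed, some extension of r gives β the same colour, and then tree-likeness and elementarity apply.

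Let a $\lambda_i^+$-closed poset $\mathbb Q'$ add a $2^\mu$-embedding k with critical point $\kappa_i$. As in Step 2, there is $\beta^*$ above $k[\mu]$ that lies in $k(Y_r)$ for every $r\le q$. For each $\alpha\in Y_q$, the ordinal k(α) is then linked to $\beta^*$ in the image system. So let $\dot h(\alpha)$ name a pair $(\xi,\eta)\in\lambda_i\times\lambda_i$ with
$$(k(\alpha),\xi)\ k(R_c)\ (\beta^*,\eta).$$
If α < β and some condition forces $\dot h(\alpha)=\dot h(\beta)=(\xi,\eta)$, then $(\alpha,\xi)\,R_c\,(\beta,\xi)$. This follows from tree-likeness and elementarity, as k(ξ) = ξ.

Apply Lemma 3.1(b) to $\mathbb Q'$ and the cobounded filter on the unbounded set $Y_q$, with $\nu=\lambda_i$ and τ = 2. We get a 2-stable pair $(q',e)$ for $\dot h$, say with e = (ξ,η). Put $A=Y_{\dot h}(q',e)$, which is unbounded.

Let α < β be in A, as witnessed by $r_0,r_1\le q'$. Choose δ > β in $Y_{\dot h}(r_0,e)\cap Y_{\dot h}(r_1,e)$. Then both (α,ξ) and (β,ξ) are $R_c$-below (δ,ξ), so $(\alpha,\xi)\,R_c\,(\beta,\xi)$. Hence $A\times\{\xi\}$ is a cofinal branch. This completes the proof of Theorem B. ∎

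## 6. The global model

The next lemma is standard. We include its proof because the closure of the forcing is essential.

**Lemma 6.1.** *Let ν < κ, with ν regular and κ supercompact. Let G be $\mathrm{Col}(\nu,{<}\kappa)$-generic, let $\mathbb R\in V[G]$ be κ-directed closed, and let H be $\mathbb R$-generic over V[G]. Then in V[G][H], κ is generically supercompact by ν-closed forcing.*

*Proof.* It suffices to treat large γ. So assume that the underlying set of $\mathbb R$ is contained in γ and that $\mathbb R$ has a name of hereditary size at most γ. In V take $j:V\to M$ with critical point κ, with j(κ) > γ, and with M closed under γ-sequences. Then $\mathbb R\in M[G]$.

Let $\mathbb C=\mathrm{Col}(\nu,[\kappa,j(\kappa)))$. It is ν-closed in V[G][H]. By absorption, $\mathbb C$ is equivalent to $\mathbb R\times\mathbb C$ in M[G]. So if H′ is $\mathbb C$-generic over V[G][H], there is an M-generic filter $G^*\supseteq G$ on $\mathrm{Col}(\nu,{<}j(\kappa))$ with
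$$M[G^*]=M[G][H][H'].$$

Lift j to $V[G]\to M[G^*]$. The set j[H] belongs to $M[G^*]$, is directed, and has size less than j(κ) there. It therefore has a lower bound $m\in j(\mathbb R)$.

Every sequence of ordinals of length less than ν in V[G][H][H′] lies in V, hence in M. Thus $j(\mathbb R)$ is ν-closed in V[G][H][H′]. Forcing with it below m lifts j to a γ-embedding with domain V[G][H]. Altogether we have used a two-step iteration of ν-closed posets over V[G][H]. ∎

### Proof of Theorem A

Assume there is a proper class of supercompact cardinals. We may assume that no regular cardinal is a limit of supercompacts. Otherwise pass to $V_\Omega$, where Ω is the least inaccessible such that $V_\Omega$ has a proper class of supercompacts.

Put $\kappa_0=\omega$, and let $\kappa_{\alpha+1}$ be the least supercompact above $\kappa_\alpha$. For limit δ put
$$\sigma_\delta=\sup_{\alpha<\delta}\kappa_\alpha,\qquad\kappa_\delta=\sigma_\delta^+.$$
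Each $\sigma_\delta$ is singular. Let $\langle\mathbb P_\alpha:\alpha\in\mathrm{Ord}\rangle$ be the full support iteration that forces with $\mathrm{Col}(\kappa_\alpha,{<}\kappa_{\alpha+1})$ at stage α. Write $W_\alpha$ for the extension by $\mathbb P_\alpha$, and W for the final extension.

**Cardinals and GCH.** By the usual induction:

* $|\mathbb P_\alpha|<\kappa_{\alpha+1}$;
* $\kappa_\alpha$ is regular in $W_\alpha$;
* for β > α, the model $W_\beta$ is a $\kappa_\alpha$-directed closed extension of $W_\alpha$.

Let us check regularity at a limit δ. If $\sigma_\delta^+$ were singular in $W_\delta$, its cofinality there would be less than $\kappa_\alpha$ for some α < δ. A witnessing sequence would lie in $W_\alpha$. This is impossible, since $|\mathbb P_\alpha|<\sigma_\delta$.

The tails of the iteration are increasingly closed. Hence W satisfies ZFC, and each rank initial segment of W agrees with that of $W_\beta$ for all large β. The infinite regular cardinals of W are the $\kappa_\alpha$, and its singular cardinals are the $\sigma_\delta$.

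All subsets of $\kappa_\alpha$ in W lie in $W_{\alpha+1}$, where $2^{\kappa_\alpha}=\kappa_{\alpha+1}$. All subsets of $\sigma_\delta$ in W lie in $W_\delta$. There are fewer than $\kappa_{\delta+1}$ of them, so stage δ collapses their number to $\kappa_\delta$. Thus W satisfies GCH.

**The conclusions hold in $W_\beta$.** Fix a limit δ and β ≥ δ. Put $\lambda=\sigma_\delta$ and $\mu=\kappa_\delta$.

The statement $(\ast)_\lambda$ holds in $W_\beta$ and in every $\mathrm{Col}(\mu,\gamma)$-extension of $W_\beta$. Indeed, λ is a singular strong limit there. For each α < δ, the cardinal $\kappa_{\alpha+1}$ is supercompact in $W_\alpha$, and the model in question is a $\kappa_{\alpha+1}$-directed closed extension of $W_{\alpha+1}$. By Lemma 6.1, $\kappa_{\alpha+1}$ is generically supercompact there by $\kappa_\alpha$-closed forcing.

Theorem B now gives parts (1) and (3) for λ in $W_\beta$.

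For part (2), let H × G be generic over $W_\beta$ for $\mathbb R\times\mathbb S$, where $\mathbb R$ is μ-closed and $|\mathbb S|<\lambda$. Let d be a thin list on $P_\mu\Theta$ in $W_\beta[H][G]$. In $W_\beta$ choose $\gamma=\gamma^{<\mu}\ge|\mathbb R|+\mu$, and let H′ be $\mathrm{Col}(\mu,\gamma)^{W_\beta}$-generic over $W_\beta[H][G]$.

By absorption, $W_\beta[H][H']$ is a $\mathrm{Col}(\mu,\gamma)$-extension of $W_\beta$, so it satisfies $(\ast)_\lambda$. By Theorem B, ITP(μ) holds in $W_\beta[H][H'][G]$.

By Easton's lemma, H′ adds no sequences of length less than μ over $W_\beta[H][G]$. So d is still a thin list on the same set $P_\mu\Theta$, and it has an ineffable branch b in the larger model. Lemma 4.1, with ground model $W_\beta[H]$, shows that $b\in W_\beta[H][G]$. Clubs of this model remain clubs in the larger one, so b is ineffable in $W_\beta[H][G]$. This proves (2) for λ in $W_\beta$.

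**The conclusions hold in W.** A failure of (1), (2) or (3) for λ in W would be witnessed in a sufficiently large rank initial segment of W. It would therefore be a failure in $W_\beta$ for all large β, which we have excluded. ∎

## 7. Proof of Theorem C

Use the model $W_\omega$. Its construction needs only the supercompacts $\kappa_1<\kappa_2<\cdots$. In it $\kappa_n=\aleph_n$, $\lambda=\aleph_\omega$ and $\mu=\aleph_{\omega+1}$. Section 6, with β = δ = ω, gives (1)–(3). The other two properties are known for this model, by the arguments of [M]. We recall the proofs.

**Approachability.** We need a sequence $\langle a_\xi:\xi<\mu\rangle$ such that club many δ < μ have a cofinal subset of order type cf δ whose proper initial segments all lie in $\{a_\xi:\xi<\delta\}$.

In V, write each β < μ as an increasing union of sets $B_{\beta,i}$, i < ω, each of size less than λ. In $W_\omega$, enumerate all subsets of these sets as $\langle a_\xi:\xi<\mu\rangle$. Since λ is a strong limit, there is a club of limit ordinals δ such that all subsets of the $B_{\beta,i}$ with β < δ are enumerated before δ.

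Fix such a δ. If cf δ = ω, any cofinal ω-sequence works. Suppose $\operatorname{cf}\delta=\kappa_n$ with n > 0. In V, take a $\kappa_n$-complete ultrafilter U on δ containing the tails. For some i, the set
$$X=\{\alpha<\delta:\{\beta<\delta:\alpha\in B_{\beta,i}\}\in U\}$$
is unbounded in δ. Every subset of X of size less than $\kappa_n$ in V is contained in some $B_{\beta,i}$ with β < δ. The same holds in $W_\omega$, because $\mathbb P_\omega$ is a $\kappa_n$-c.c. forcing followed by a $\kappa_n$-closed one. So any cofinal subset of X of order type $\kappa_n$ works.

**Reflection.** Let $S\subseteq\mu$ be stationary. We may assume that all its points have cofinality $\aleph_n$. By a theorem of Shelah [Sh], approachability implies that $\aleph_{n+1}$-closed forcing preserves the stationarity of S.

Use such a forcing to add a μ-embedding $j:W_\omega\to M$ with critical point $\aleph_{n+2}$. Put $\rho=\sup j[\mu]<j(\mu)$; this ordinal has uncountable cofinality. The map j is continuous at points of cofinality at most $\aleph_n$. So if $C\in M$ is club in ρ, then $j^{-1}[C]$ is unbounded in μ. It has a limit point $\alpha\in S$, and then $j(\alpha)\in C\cap j(S)$. Thus j(S) reflects at ρ in M, and S reflects by elementarity. ∎
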